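\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bs}{\backslash}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sym}{\mathrm{sym}^2}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The second moment of symmetric square $L$-functions on ${\rm GL}(3)$}
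\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the harmonic second moment of symmetric square $L$-functions of cusp forms on ${\rm PGL}(3)$ of prime level $p$ has order of magnitude $p^2\log p$, as random matrix theory predicts. The family has size $p^2$ and conductor $p^3$, and the bound lies far outside the range of the known large sieve inequalities. We deduce that a proportion $\gg 1/\log p$ of the central values is non-zero, a zero density theorem up to the critical line, and Hardy's theorem for almost all of these degree 6 $L$-functions. The main ingredient is a bound, uniform in the level, for the mass of a metaplectic Eisenstein series in the cusps.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The second moment in prime level}

Let $p$ be a large prime. Let $\mathcal B(p)$ be the set of cuspidal automorphic representations $\pi$ of ${\rm PGL}(3)$ over $\Q$ that have conductor $p$ and are spherical at infinity, with spectral parameter $\mu_\pi$ and Fourier coefficients $A_\pi(m,n)$. The symmetric square $L$-function of $\pi$ has degree 6 and conductor $p^3$.

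Blomer and Comtat \cite{BC} evaluated the twisted first moment of these $L$-functions. They deduced that some central value is non-zero, and that the $2k$-th moment is $\gg p^2(\log p)^{k^2}$. Linn \cite{Li} obtained corresponding results in the spectral aspect. To say anything about a typical member of the family one also needs an upper bound. For the second moment, the convexity bound gives only $p^{7/2+\eps}$. The approximate functional equation involves the coefficients $A_\pi(1,c^2)$ with $c^2\le p^3$, whereas the large sieve of Blomer, Buttcane and Maga \cite[Theorem 3]{BBM} is sharp for indices up to $p^{3/4}$. Even an ideal large sieve for arbitrary sequences would stop at $p^2$.

In this paper we prove the sharp upper bound. As in \cite{BC}, a superscript $(2)$ means that the Euler factor at 2 is omitted, and $L^*(s,\pi,\sym)=L^{(2)}(s,\pi,\sym)/L_2(s,\tilde\pi,\sym)$. We fix a test function $h$ that is admissible in \cite[Theorem 1]{BC}, non-negative on the automorphic spectrum and positive on the tempered spectrum, see \cite[(5.4)]{BC}. In particular $h$ decays rapidly.

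\begin{theorem}\label{thm1}
There is an absolute constant $A$ such that
\[
\sum_{\substack{\pi\in\mathcal B(p)\\ \|\mu_\pi\|\le T}}\frac{|L^{(2)}(1/2+it,\pi,\sym)|^2}{L(1,\pi,\Ad)}\ll T^Ap^2\log p
\]
for all $T\ge 1$ and $|t|\le T$. Consequently
\begin{equation}\label{order}
\sum_{\pi\in\mathcal B(p)}\frac{|L^*(1/2,\pi,\sym)|^2}{L(1,\pi,\Ad)}h(\mu_\pi)\asymp p^2\log p .
\end{equation}
\end{theorem}

The lower bound in \eqref{order} is \cite[Corollary 3]{BC}. The upper bound is the Lindel\"of hypothesis on average, with the correct power of the logarithm. For ${\rm GL}(2)$ the corresponding bound, up to a factor $p^\eps$, is a theorem of Iwaniec and Michel \cite{IM}.

For the applications we write
\[
\E\, a_\pi=\frac1{p^2}\sum_{\pi\in\mathcal B(p)}\frac{h(\mu_\pi)}{L(1,\pi,\Ad)}a_\pi ,
\]
and we call $\E\,\mathbf 1_{\mathcal C}$ the \emph{mass} of a set $\mathcal C\subseteq\mathcal B(p)$. The whole family has bounded mass. The first moment and the convexity bound show that the non-zero central values have mass $\gg p^{-3/4-\eps}$. We can now come within a logarithm of a positive proportion.

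\begin{cor}\label{cor2}
The set of $\pi\in\mathcal B(p)$ with $L^*(1/2,\pi,\sym)\ne0$ has mass $\gg1/\log p$.
\end{cor}

Let $N_\pi(\sigma,T)$ be the number of zeros of $L(s,\pi,\sym)$ with $\Re s\ge\sigma$ and $|\Im s|\le T$.

\begin{cor}\label{cor3}
There are constants $A,c>0$ such that for $T\ge1$ and $1/2+1/\log p\le\sigma\le1$ we have
\[
\E\,N_\pi(\sigma,T)\ll T^Ap^{-c(\sigma-1/2)}(\log p)^2 .
\]
\end{cor}

Thus, outside a set of mass $o(1)$, all zeros of bounded height satisfy $\Re s\le 1/2+O(\log\log p/\log p)$. We can also produce zeros on the critical line itself.

\begin{cor}\label{cor4}
Fix an interval $I\subseteq\R$ of positive length. For all $\pi\in\mathcal B(p)$ outside a set of mass $o(1)$, the function $L(s,\pi,\sym)$ has a zero $1/2+it$ with $t\in I$.
\end{cor}

\textbf{Remarks.} We obtain neither an asymptotic formula in \eqref{order} nor a positive proportion in Corollary \ref{cor2}. The obstacle is described in Subsection \ref{13}. Towards the Ramanujan conjecture we use only the Kim--Sarnak exponent $5/14$. In particular we do not need Gan's adjoint lift, which is used in \cite{Li} to control the local factors at $2$ and $\infty$ and the harmonic weights.

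\subsection{A Bessel inequality}

Theorem \ref{thm1} is derived from a stronger inequality that contains no logarithm.

\begin{theorem}\label{thm5}
There is an absolute constant $A$ such that
\[
\sum_{\substack{\pi\in\mathcal B(p)\\ \|\mu_\pi\|\le T}}\frac1{L(1,\pi,\Ad)}\Big|\int_\R\phi(t)L^{(2)}(1/2+it,\pi,\sym)\,dt\Big|^2\ll T^Ap^2\int_\R|\phi(t)|^2(1+|t|)^Adt
\]
for all $T\ge1$ and all measurable $\phi$ for which the right hand side is finite.
\end{theorem}

No smoothness is required of $\phi$. Taking $\phi(t)$ to be $X^{it}$ times a fixed Mellin transform, we get square-root cancellation on average for smooth sums of the Dirichlet coefficients of \emph{every} length $X$.

\subsection{Theta functions and escape of mass}\label{13}

The proof of Theorem \ref{thm5} does not use the Kuznetsov formula. By Patterson and Piatetski-Shapiro \cite{PPS} and Bump and Ginzburg \cite{BG}, the $L$-function is the integral of a cusp form against a product $\Theta E$. Here $\Theta$ is a theta function and $E$ is an Eisenstein series, both on the double cover of $\GL(3)$. We take $\Theta$ independent of $p$ and put the level into $E$. The integration against $\phi$ turns $E$ into a square-integrable wave packet $D$, and we would like to apply Bessel's inequality to $\Theta D$. This way of bounding second moments goes back to Bernstein and Reznikov \cite{BR}. It was applied to $\GL(n)\times\GL(n)$ by Blomer \cite{Bl} and Jana \cite{Jn}, and related arguments with half-integral weight on $\GL(2)$ are due to Nelson \cite{Ne}.

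The difficulty is that $\Theta$ is unbounded, while $\Gamma_0(p)$ has cusps of width $p$ in which the non-constant terms of $D$ do not decay until very late. The following statement, whose notation is explained in Subsection \ref{22}, is the core of the paper.

\begin{prop}\label{main}
Let $\Theta$ be a fixed $K$-finite theta function, let $D$ be the wave packet \eqref{D} of level $p$, and let $\mathcal M$ be the bound \eqref{M} for its squared norm. There is a function $u\in L^2([G])$ with $\|u\|^2\ll_\Theta\mathcal M$ such that $\int_{[G]}\varphi\,u=\int_{[G]}\varphi\,\Theta D$ for all smooth cusp forms $\varphi$.
\end{prop}

This is a quantitative statement about non-escape of mass, in the spirit of \cite{So}. For the generic Fourier coefficients of $D$ we use the uniqueness of Whittaker models to compare level $p$ at a given height with fixed level at other heights, where a lattice point count suffices. The degenerate coefficients are quadratic Dirichlet $L$-values on the line $\Re s=3/4$, and for these we use Heath-Brown's large sieve \cite{HB}.

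On compact sets we only use that $\Theta$ is bounded. An asymptotic formula, or a mollifier, would require in addition that $|D|^2$ equidistributes when tested against products of two theta functions. We have not been able to prove this.

\section{Theta functions and Eisenstein series}

\subsection{Theta functions}

Let $G=\GL(3)$, with centre $Z$ and upper triangular Borel subgroup $B=\mathsf TN$. Let $P_1,P_2\supseteq B$ be the parabolic subgroups of types $(2,1)$ and $(1,2)$, with unipotent radicals $U_1,U_2$. We embed $\GL(2)$ in the upper left corner, put $N'=N\cap\GL(2)$, and write $n_{ij}(x)$ for the elementary unipotent matrices. The groups $K={\rm O}(3)\times G(\hat\Z)$ and $K_\ell=G(\Z_\ell)$, the space $[G]=Z(\A)G(\Q)\bs G(\A)$, and the quotients $[U]=U(\Q)\bs U(\A)$ for unipotent $U$ carry probability measures. We write $F_U$ for the constant term of $F$ along $U$, and $\psi$ for the standard character of $\A/\Q$.

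For $g=n\diag(t_1,t_2,t_3)k$, locally or globally, put
\[
y_1=|t_2/t_3|,\qquad y_2=|t_1/t_2|,\qquad H_1=y_1^2y_2,\qquad H_2=y_1y_2^2 .
\]
The Haar measure has density $(y_1y_2)^{-2}$ with respect to $dn\,d^\times y_1\,d^\times y_2\,dk$. The letter $A$ denotes a large absolute constant that may change from line to line.

Let $\tilde G(\A)$ be the double cover of Kazhdan and Patterson \cite{KP}. It splits over $G(\Q)$, over $N(\A)$, over $K_\ell$ for odd $\ell$, and over the principal congruence subgroup $K(2^\nu)\subseteq G(\hat\Z)$. Here $\nu$ is a fixed, sufficiently large even integer. The preimage of $Z(\A)$ is central. The product of two genuine functions is a function on $G(\A)$.

Let $\boldsymbol\theta_2$ and $\boldsymbol\theta_3$ be the untwisted exceptional representations of the covers of $\GL_2(\A)$ and $\GL_3(\A)$, and let $\omega$ be the central character of $\boldsymbol\theta_3$. They occur in the discrete spectrum and are unramified at all odd primes. We quote the following facts from \cite[Chapters I, II]{KP}, \cite{BG}, \cite{GP} and \cite{Ta}.

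\medskip

(T1) The constant terms of $\boldsymbol\theta_2$ and $\boldsymbol\theta_3$ along the Borel subgroup transform under the squares in the torus by $y_2^{1/4}$ and $(y_1y_2)^{1/2}$ respectively. Hence, by the usual approximation by constant terms \cite[I.2, I.4]{MW}, a $K$-finite $\Theta\in\boldsymbol\theta_3$ satisfies
\begin{equation}\label{growth}
\Theta\ll(y_1y_2)^{1/2},\qquad \Theta-\Theta_{U_i}\ll_j y_i^{-j}(y_1y_2)^{1/2}\qquad(y_1,y_2\ge1/2,\ j\ge0).
\end{equation}

(T2) The representation $\boldsymbol\theta_2$ is the even Weil representation. The representation $\boldsymbol\theta_3$ has no Whittaker model. Its constant terms along $U_1$ and $U_2$ lie in twists of $\boldsymbol\theta_2$ on the Levi subgroups.

\medskip

(T3) For $\Theta\in\boldsymbol\theta_3$ and $\vartheta\in\boldsymbol\theta_2$ put
\[
Q(g)=\int_{[N]}\Theta(ng)\bar\psi(n_{23})\,dn,\qquad R(g)=\int_{[N']}\vartheta(ng)\bar\psi(n_{12})\,dn .
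\]
These functionals are non-zero, and they are unique at the finite places. For vectors that are spherical at the odd primes $\ell$, they therefore split off local factors $Q_\ell,R_\ell$ with $Q_\ell(1)=R_\ell(1)=1$. Put $\mathsf t_{a,b}=\diag(\ell^{a+b},\ell^b,1)$. Then $|R_\ell(\mathsf t_{a,b})|\le\delta_{a\ge0}\,\ell^{-a/4}$ for all $a,b\in\Z$, and
\[
Q_\ell(\mathsf t_{a,b})R_\ell(\mathsf t_{a,b})=\delta_{2\mid a}\,\delta_{2\mid b}\,\ell^{-3a/4-b/2}\qquad(a,b\ge0).
\]

(T4) For odd $\ell$, the Jacquet module of $\boldsymbol\theta_{2,\ell}$ is an irreducible genuine representation of the covering torus. Its invariants under the integral torus form a line. Hence every Iwahori-fixed vector of $\boldsymbol\theta_{2,\ell}$ is spherical.

\subsection{Wave packets}\label{22}

Let $\mathcal I$ be the space of $K$-finite genuine functions $f$ on $U_1(\A)P_1(\Q)\bs\tilde G(\A)$ with central character $\bar\omega$ such that, for each $g$, the restriction of $f(\cdot\,g)$ to the cover of $\GL_2(\A)$ lies in $\boldsymbol\theta_2$. Put
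\[
\|f\|^2=\int_K\|f(\cdot\,k)\|_{\boldsymbol\theta_2}^2\,dk,\qquad \mathcal S(f)=\|(1+\Delta)^{d_0}f\|,
\]
where $\Delta\ge0$ is the Casimir operator of $\SO(3)$ and $d_0$ is a large absolute constant. Let $f_t=fH_1^{(1+it)/2}$, and let $E(f,t)$ be the continuation to real $t$ of $\sum_{\gamma\in P_1(\Q)\bs G(\Q)}f_t(\gamma g)$.

We use Langlands' theory in the form of \cite[Chapters IV, VI]{MW}, which includes covering groups. The series $E(f,t)$ is holomorphic at real $t$. Since $P_1$ is not self-associate, the formation of wave packets is, up to a constant, an equivariant isometry from the direct integral over $t\in\R$ of the induced representations into $L^2$. As $\boldsymbol\theta_2$ has an infinitesimal character, it follows that for $\phi\in C_c^\infty(\R)$ and $\mathcal X\in U(\mathfrak g)$ in a fixed finite set we have
\begin{equation}\label{planch}
\Big\|\mathcal X\int\phi(t)E(f,t)\,dt\Big\|^2\ll\mathcal S(f)^2\int|\phi(t)|^2(1+|t|)^Adt .
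\end{equation}

The intertwining operator sends $f_t$ to a section $f_t^*=f^*H_2^{(1-it)/2}$ induced in the same way from $\boldsymbol\theta_2$ on $P_2$, where $f^*$ depends on $t$. It is unitary and $K$-equivariant, and $f_t^*$ has the same Eisenstein series as $f_t$. There are two double cosets in $P_1\bs G/P_2$, so that
\begin{equation}\label{const}
E(f,t)_{U_2}=\mathcal E_2\big((f_t)_N\big)+f_t^*,\qquad E(f,t)_{U_1}=\mathcal E_1\big((f_t^*)_N\big)+f_t .
\end{equation}
Here $\mathcal E_i(F)$ is the continuation of the rank one series $\sum_{\gamma\in B(\Q)\bs P_i(\Q)}F(\gamma g)$. The second formula follows from the first, applied to $f_t^*$.

Now let $f^\circ\in\mathcal I$ be fixed by $K(2^\nu)$. Put $\xi_p(g)=p^2+p+1$ if the last row of $g_p$ reduces to $(0:0:1)\in\mathbb P^2(\F_p)$, and $\xi_p(g)=0$ otherwise. For $\phi\in C_c^\infty(\R)$ we define
\begin{equation}\label{D}
f=\xi_pf^\circ,\qquad D=\int\phi(t)E(f,t)\,dt,
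\end{equation}
\begin{equation}\label{M}
\mathcal M=p^2\,\mathcal S(f^\circ)^2\int|\phi(t)|^2(1+|t|)^Adt .
\end{equation}
We have $\mathcal S(f)\asymp p\,\mathcal S(f^\circ)$, and so $\|D\|^2\ll\mathcal M$.

\section{Local computations I: the integral representation}

We choose test vectors for which the local integrals at $2$ and $\infty$ do not depend on $\pi$.

\begin{lemma}\label{test}
There are $K(2^\nu)$-fixed vectors $f_n^\circ\in\mathcal I$ for $n\in2\mathbb N$, constants $c_n$ with $\sum_n|c_n|\mathcal S(f_n^\circ)<\infty$, and finitely many $\mathcal X_j\in U(\mathfrak g)$ and $K$-finite $\Theta_j\in\boldsymbol\theta_3$, all independent of $p$, with the following property. Let $t_0\in\R$. There are a smooth function $\Psi(t)\asymp1$ on $[t_0-1,t_0+1]$, and for each $\pi\in\mathcal B(p)$ a smooth vector $\varphi_\pi\in\pi$, such that
\begin{equation}\label{norm}
\|\mathcal X_j\varphi_\pi\|^2\ll(1+\|\mu_\pi\|+|t_0|)^AL(1,\pi,\Ad)
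\end{equation}
and
\begin{equation}\label{period}
\Psi(t)L^{(2)}(1/2+it,\pi,\sym)=\sum_nc_n\sum_j\int_{[G]}(\mathcal X_j\varphi_\pi)\,\Theta_j\,E(\xi_pf_n^\circ,t).
\end{equation}
The series converges uniformly for $|t-t_0|\le1$, and $\Psi$ does not depend on $\pi$.
\end{lemma}

\textbf{Proof.} Fix $K$-finite $\Theta\in\boldsymbol\theta_3$ and $\vartheta\in\boldsymbol\theta_2$, spherical at all odd primes, with $Q(1)=R(1)=1$. Let $\varphi=\varphi_\pi$ have $\bar\psi$-Whittaker function $W=\prod_vW_v$. For odd $\ell$, including $\ell=p$, we take $W_\ell$ to be the newvector with $W_\ell(1)=1$.

At $2$ and $\infty$ we prescribe the restrictions to $\GL(2)$ to be $\Phi_2$ and $|\det|^{-it_0/2}\Phi_\infty$, where $\Phi_2,\Phi_\infty$ are fixed bump functions supported near the identity modulo $N'$. At $2$ such a vector is obtained from the spherical vector by two averages against characters. An average over a compact open subgroup of $U_1(\Q_2)$ localizes the last row near $(0,1)$. An average over a compact open subgroup of $N'(\Q_2)$ then localizes the first diagonal entry near $1$. These operations do not depend on $\pi$, so $W_2$ has level dividing $2^\nu$ if $\nu$ is large enough.

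At $\infty$ the vector exists by \cite[Proposition 5]{Ja}. Let $\mathfrak n_\psi$ be the span of the elements $X-d\bar\psi(X)$ with $X\in\mathfrak n$. Modulo $\mathfrak n_\psi U(\mathfrak g)$, the three Casimir elements eliminate in turn the matrix units $e_{33},e_{32},e_{31}$. Hence
\[
U(\mathfrak g)=\mathfrak n_\psi U(\mathfrak g)+U(\mathfrak{gl}_2)\,\mathfrak Z(\mathfrak g),
\]
where $\mathfrak Z(\mathfrak g)$ is the centre. On $\GL_2(\R)$, every derivative $\mathcal XW_\infty$ is therefore a combination of derivatives of the prescribed function, with coefficients that are continuous on $\GL_2(\R)$ and polynomial in $\mu_\pi$. By Rankin--Selberg theory,
\[
\|\mathcal X\varphi\|^2\asymp L^{(2p)}(1,\pi,\Ad)\int_{N'\bs\GL_2(\R)}|\mathcal XW_\infty|^2\prod_{\ell=2,p}\int_{N'\bs\GL_2(\Q_\ell)}|W_\ell|^2 .
\]
By \cite[Theorem 4.1]{Mi} and \cite[Lemma 1]{BC}, the numbers $p^{a+b}W_p(\mathsf t_{a,b})$ are Schur polynomials in parameters of absolute values $p^{-1/2},1,0$. The integral at $p$ is thus bounded, and \eqref{norm} holds for any fixed $\mathcal X$.

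For $\Re s$ large and $k$ in the preimage $\SU(2)$ of $\SO(3)$, put
\[
\mathcal P(k,s)=\int_{\GL_2(\Q)\bs\GL_2(\A)}\int_{[U_1]}(\varphi\Theta)(ugk)\,du\;\vartheta(g)|\det g|^{s/2-3/4}dg .
\]
Insert the Fourier expansion of $\varphi$. Since $\Theta$ is not generic, its $\psi$-coefficient along $U_1$ is $Q$. Hence
\[
\mathcal P(k,s)=\int_{N'(\A)\bs\GL_2(\A)}W(gk)Q(gk)R(g)|\det g|^{s/2-3/4}dg .
\]
Let $\ell$ be odd, with Satake parameters $\alpha_1,\alpha_2,\alpha_3$, one of which is $0$ if $\ell=p$. By (T3) and Littlewood's identity for Schur polynomials of even partitions, the factor at $\ell$ is
\[
\sum_{a,b\ge0}s_{(2a+2b,2b,0)}(\alpha)\,\ell^{-(a+2b)s}=\frac{1-(\alpha_1\alpha_2\alpha_3)^2\ell^{-3s}}{\prod_{i\le j}(1-\alpha_i\alpha_j\ell^{-s})} .
\]
In view of \cite[Proposition 2]{BC} we obtain
\begin{equation}\label{euler}
\mathcal P(k,s)=\frac{L^{(2)}(s,\pi,\sym)}{\zeta^{(2p)}(3s)}\,\mathcal P_0(k,s),
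\end{equation}
where $\mathcal P_0$ is the same integral over $\R\times\Q_2$. The function $\mathcal P_0(1,s)$ is entire and independent of $\pi$. If the supports of $\Phi_2,\Phi_\infty$ are small enough, then
\[
\Psi(t)=\mathcal P_0(1,1/2+it)/\zeta^{(2p)}(3/2+3it)\asymp1\qquad(|t-t_0|\le1).
\]

It remains to express the value at $k=1$ through Eisenstein series. For even $n$ let $\chi_n$ be the character of the $n$-dimensional irreducible representation of $\SU(2)$. We normalize $\Delta$ so that $(1+\Delta)\chi_n=n^2\chi_n$. Let $\chi_n'$ be the product of $\chi_n$ and the indicator function of $K(2^\nu)$, viewed as a genuine function on $\tilde K$. Extend $\vartheta$ to $\tilde P_1(\A)$ by $\bar\omega$ on the centre and trivially on $U_1$, and put
\[
f_n^\circ(gk)=\int_{\tilde K\cap\tilde P_1}\vartheta(gm^{-1})\chi_n'(mk)\,dm\qquad(g\in\tilde P_1(\A),\ k\in\tilde K).
\]
Then $\mathcal S(f_n^\circ)\ll n^{2d_0}$. On $K_p$ the function $\xi_p$ has mean $1$ and is supported on a subgroup that fixes $\varphi\Theta$. With $s=1/2+it$, unfolding gives
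\[
\int_{[G]}\varphi\,\Theta\,E(\xi_pf_n^\circ,t)=c\int_{\SU(2)}\chi_n(k)\mathcal P(k,s)\,dk
\]
for a fixed $c>0$. The same formula holds for derivatives of $\varphi$ and $\Theta$. By the Peter--Weyl theorem, with $\kappa=d_0+2$,
\[
\mathcal P(1,s)=\sum_{n\in2\mathbb N}n^{1-2\kappa}\int_{\SU(2)}\chi_n(k)\,(1+\Delta)^\kappa\mathcal P(k,s)\,dk .
\]
Leibniz' rule gives $(1+\Delta)^\kappa(\varphi\Theta)=\sum_j(\mathcal X_j\varphi)\Theta_j$. This proves \eqref{period} for $\Re s$ large, with $c_n=n^{1-2\kappa}/c$.

Finally we continue the identity. At $2$ and $\infty$, the function $W$ is a finite sum of finite functions on the torus times Schwartz functions of the simple roots that are smooth on the compact group \cite[\S4]{JS}. By (T2) and the Schr\"odinger model, the same holds for $Q$ and $R$ on each square class, in terms of the square roots of the simple roots. Hence $\mathcal P_0(\cdot,s)$ continues meromorphically as a $C^\infty(\SU(2))$-valued function. By \eqref{euler}, the series in \eqref{period} converges locally uniformly, to the left hand side, outside a discrete set of $s$. Each of its terms is holomorphic at every real $t$. The maximum principle gives uniform convergence near the exceptional real points as well. \qed

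\section{Local computations II: Whittaker coefficients}

For a genuine automorphic function $F$ with unitary central character, let $W_F$ be its $\psi$-Whittaker coefficient. For $i=1,2$ and $Y>0$ put
\[
\mathcal N_i(F,Y)=Y\int_{\substack{Z(\A)N(\A)\bs G(\A)\\ Y\le H_i\le2Y}}|W_F(g)|^2dg .
\]
This is essentially the mean square of the generic part of $F$ on the horospheres of $P_i$ at height about $Y$. In this section we prove

\begin{prop}\label{generic}
We have $\mathcal N_i(D,Y)\ll\mathcal M$ for $i=1,2$ and all $Y>0$.
\end{prop}

We begin with functions of fixed level.

\begin{lemma}\label{fixed}
Let $F$ be smooth and fixed by $K(2^\nu)$. Uniformly in $Y>0$ we have $\mathcal N_i(F,Y)\ll\sum_{\mathcal X}\|\mathcal XF\|^2$, where $\mathcal X$ runs through a fixed finite subset of $U(\mathfrak g)$.
\end{lemma}

\textbf{Proof.} We treat $i=1$. For $i=2$ one exchanges $y_1$ and $y_2$ and uses the dual lattice.

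On the support of $W_F$, the finite places contribute at most $2^\nu$ to each of $y_1,y_2$. Differentiating along the simple root groups at $\infty$, we obtain
\[
|W_F|\ll\max(1,y_1)^{-2}\max(1,y_2)^{-2}\sum_{\mathcal X}|W_{\mathcal XF}| .
\]
After a dyadic decomposition, it suffices to show that for $Y_1,Y_2\ge1$ the region $y_1\le Y_1$, $y_2\le Y_2$ contributes $O((Y_1Y_2)^3\|F\|^2)$ to $\mathcal N_1(F,Y)$. We may assume $Y\le Y_1^2Y_2$. Put
\begin{equation}\label{ht}
\hgt_1(g)=\max\Big(1,\max_{\gamma\in P_1(\Q)}y_2(\gamma g)\Big)\le\max\big(y_2(g),y_2(g)^{-1}\big).
\end{equation}
In our region $y_2\ge Y/Y_1^2$, so that $\hgt_1\le V:=Y_2+Y_1^2/Y$. By Bessel's inequality, first on $[N']$ and then on $[U_1]$, the contribution is at most
\[
Y\int_{\substack{Z(\A)P_1(\Q)\bs G(\A)\\ Y\le H_1\le2Y,\ \hgt_1\le V}}|F(g)|^2dg .
\]

We fold this integral onto $[G]$. A point of $[G]$ determines a lattice $\Lambda\subseteq\R^3$ of covolume $1$, up to isometry. Its preimages correspond to the primitive vectors $\pm v\in\Lambda$ with $\|v\|^{-3}\in[Y,2Y]$ for which the plane lattice $\Lambda/\Z v$ has height at most $V$. This plane lattice has covolume $\asymp Y^{1/3}$, so its second minimum is $\ll(VY^{1/3})^{1/2}$. If such a vector $v$ exists, then all successive minima of $\Lambda$ are $\ll\rho:=Y^{-1/3}+(VY^{1/3})^{1/2}$. The number of such vectors is then $O(\rho^3)$. Finally,
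\[
Y\rho^3=\big(1+(VY)^{1/2}\big)^3\ll(Y_1Y_2)^3 . \qed
\]

Next we compute at $p$. Let $w$ be the permutation matrix with rows $e_2,e_3,e_1$, and put $u(x,y)=n_{12}(x)n_{13}(y)$. The last row of $wu(x,y)$ is $(1,x,y)$. Let $R_t$ be the genuine function on $\tilde G(\Q_p)$ with central character $\bar\omega_p$ that is left invariant under $U_1$, right invariant under $K_p$, and equal to $R_pH_1^{(1+it)/2}$ on the cover of $\GL_2(\Q_p)$. For $v\in\mathbb P^2(\F_p)$ put
\[
J_v(g)=\iint R_t(wu(x,y)g)\bar\psi(x)\,dx\,dy,
\]
where we integrate over those $(x,y)\in\Q_p^2$ for which the last row of $wu(x,y)g$ reduces to $v$. The calculation below shows that this is entire in $t$. Put
\[
J=\sum_vJ_v,\qquad r_t(g)=(p^2+p+1)\frac{J_{(0:0:1)}(g)}{J(1)} .
\]

\begin{lemma}\label{local}
For real $t$ we have $|J(1)|=1+O(p^{-1/4})$ and
\[
\int_{Z(\Q_p)N(\Q_p)\bs G(\Q_p)}|r_t(g)|^2H_i(g)\,dg\ll p^2\qquad(i=1,2).
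\]
\end{lemma}

\textbf{Proof.} Put $\rho_v(a,b)=p^{a+b}|J_v(\mathsf t_{a,b})|$ for $a,b\in\Z$. Right translation by $K_p$ permutes the $J_v$ transitively. Given the first claim, the second one therefore amounts to
\begin{equation}\label{goal}
\sum_v\sum_{a,b}\rho_v(a,b)^2\big(p^{-a-2b}+p^{-2a-b}\big)\ll1 .
\end{equation}

In the integral for $J_v(\mathsf t_{a,b})$, move $\mathsf t_{a,b}$ to the left and rescale $x,y$. The Jacobian is $p^{-2a-b}$, the character becomes $\bar\psi(p^ax)$, and the condition becomes $(1:x:y)\equiv v$. The conjugate $w\mathsf t_{a,b}w^{-1}$ has $H_1=p^{2a+b}$ and $y_2=p^{-b}$. Define $d,e\ge0$ and $z$ by
\[
p^d=\max(1,|x|),\qquad z=\begin{cases}y,&d=0,\\ y/x,&d\ge1,\end{cases}\qquad p^e=\max(1,|z|).
\]
Two rank one Iwasawa decompositions show that $wu(x,y)$ has $H_1=p^{-3(d+e)}$ and $y_2=p^{e-d}$. Its $n_{12}$-coordinate is $\pm z$ if $d\ge1$, and $0$ if $d=0$. Its torus part is the product of a coroot evaluated at $x$ (if $d\ge1$) and a coroot evaluated at $z$ (if $e\ge1$). On the cover these introduce only Hilbert symbols. For fixed $(d,e)$ the integrand is thus a constant multiple of
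\[
\eta(x)\eta'(z)\,\psi\big(-p^ax\pm\delta_{d\ge1}p^bz\big).
\]
Here $\eta,\eta'$ are trivial or quadratic characters of the unit parts, and they are absent if $d=0$ and $e=0$ respectively.

By (T3) the integrand vanishes unless $e\le b+d$. The set with given $(d,e)$ has measure at most $p^{2d+e}$, so the trivial bound for its contribution to $\rho_v(a,b)$ is
\begin{equation}\label{triv}
p^{a+b}\cdot p^{-2a-b}\cdot p^{2d+e}\cdot p^{(2a+b-3d-3e)/2}\cdot p^{(e-b-d)/4}=p^{(b+d-e)/4}.
\end{equation}
For $d\ge1$ the $x$-integral is a Gauss sum. It vanishes if $d>a+1$, and it saves a factor $p^{1/2}$ if $d=a+1$. For $d,e\ge1$ the same holds for the $z$-integral, with $(e,b)$ in place of $(d,a)$.

For $a=b=0$, the term $d=e=0$ of $J(1)$ has absolute value $1$, and the other terms are $O(p^{-1/4})$. This proves the first claim. For \eqref{goal} we distinguish three cases.

(i) The $p^2$ points $(1:*:*)$. Here $d=e=0$, and $x,y$ are fixed modulo $p$. Hence $a\ge-1$, $b\ge0$ and $\rho_v\le p^{b/4-2}$. These points give $\sum_v\rho_v^2\le p^{b/2-2}$.

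(ii) The $p$ points $(0:1:*)$. Here $d\ge1$, $e=0$, and $z$ is fixed modulo $p$. Hence $a\ge0$, $b\ge-1$ and $\rho_v\ll p^{(a+b)/4-1}$, with an additional factor $p^{-1/4}$ if $a=0$. These points give $\sum_v\rho_v^2\ll p^{(a+b)/2-1}$, with an additional factor $p^{-1/2}$ if $a=0$.

(iii) The point $(0:0:1)$. Here $e\ge1$. Hence $a,b\ge0$ and $\rho_v^2\ll p^{(a+b)/2}$.

In each case the sum \eqref{goal} is a convergent geometric series whose largest term is $O(1)$. \qed

\medskip

\textbf{Proof} of Proposition \ref{generic}. Only the big cell contributes to the Whittaker coefficient of an Eisenstein series. By (T3), the coefficients of $E(f,t)$ and $E(f^\circ,t)$ split off the factors $(p^2+p+1)J_{(0:0:1)}$ and $J$ at $p$, and they agree away from $p$. Write $g=g^pg_p$ with $g^p$ trivial at $p$. Then
\[
W_D(g^pg_p)=W_{D[g_p]}(g^p),\qquad D[g_p]=\int\phi(t)r_t(g_p)E(f^\circ,t)\,dt .
\]
The function $D[g_p]$ is fixed by $K(2^\nu)$. Integrating first over $g^p$, we obtain by positivity
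\[
\mathcal N_i(D,Y)\le\int_{Z(\Q_p)N(\Q_p)\bs G(\Q_p)}H_i(g_p)\,\mathcal N_i\Big(D[g_p],\frac Y{H_i(g_p)}\Big)dg_p .
\]
By Lemma \ref{fixed} and \eqref{planch}, this is
\[
\ll\mathcal S(f^\circ)^2\int|\phi(t)|^2(1+|t|)^A\int|r_t(g_p)|^2H_i(g_p)\,dg_p\,dt,
\]
and Lemma \ref{local} completes the proof. \qed

\section{Degenerate Fourier coefficients}

Put $C_1=D_{U_2}-D_N$ and $C_2=D_{U_1}-D_N$. For real $y_1,y_2>0$ let
\[
c_i(y_1,y_2)=\int_K\int_{[N]}|C_i(n\diag(y_1y_2,y_1,1)k)|^2\,dn\,dk .
\]

\begin{prop}\label{degenerate}
Let $\{i,j\}=\{1,2\}$ and $y_i\ge1$. Then
\[
c_i(y_1,y_2)\ll\mathcal M\big(H_j^{3/4}y_i^{1/8}+H_jy_i^{-1}\big).
\]
\end{prop}

\subsection{Quadratic $L$-functions}

For $m\in\Q^\times$ let $\chi_m$ be the character attached to $\Q(\sqrt m)$.

\begin{lemma}\label{quad}
Let $\chi$ be a Dirichlet character modulo a fixed power of $2$. For $M\ge1$ and $\tau\in\R$ we have
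\[
\sum_{\substack{|n|\le M,\ p\nmid n\\ n\text{ \rm squarefree}}}|L^{(2p)}(3/4+i\tau,\chi\chi_{pn})|^2\ll(1+|\tau|)^2\big(M+(pM)^{1/3+\eps}\big).
\]
\end{lemma}

\textbf{Proof.} The characters are ramified at $p$ and have modulus $O(pM)$. By the P\'olya--Vinogradov inequality we can truncate the Dirichlet series at $(pM)^{2/3+\eps}$, with an error $O(1+|\tau|)$. Split the rest into dyadic blocks $\sum_{c\asymp V}a_c(\frac nc)$, where $c$ is odd, $a_c$ is independent of $n$, and $|a_c|\le c^{-3/4}$. We claim that
\[
\sum_n\Big|\sum_{c\asymp V}a_c\Big(\frac nc\Big)\Big|^2\ll(M+V)V^{-1/2+\eps}.
\]
For $V\le M^{1/4}$ we extend the sum to all $|n|\le M$ and open the square. The $O(V^{1+\eps})$ pairs with $c_1c_2=\square$ give $n$-sums of size $O(M)$. The other pairs give $n$-sums of size $O(V^2)$ by periodicity. For $V>M^{1/4}$ we use \cite[Corollary 2]{HB}, which bounds the left hand side by $O((MV)^\eps(M+V)\sum_{c_1c_2=\square}|a_{c_1}a_{c_2}|)$. The lemma now follows from Minkowski's inequality. \qed

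\subsection{Half-integral weight Eisenstein series}

In this subsection we work on the double cover of $\SL_2(\A)$, with its standard compact subgroup $K'$, and put $a_y=\diag(y^{1/2},y^{-1/2})$. Let $F$ be a smooth genuine function that is left invariant under $N'(\A)$ and the rational torus. We assume that

\begin{itemize}
\item $F(a_yg)=y^{5/8+i\tau/2}F(g)$;
\item $F$ is right invariant under the principal congruence subgroup of level $2^\nu p$;
\item $F(\mathsf tk)=F(k)$ for $k\in K'$ and diagonal $\mathsf t\in\SL_2(\Z_p)$.
\end{itemize}

Let $\mathcal E$ be the Eisenstein series attached to $F$, and let $\mathcal S'(F)$ be an $L^2(K')$-Sobolev norm of sufficiently large fixed order.

\begin{lemma}\label{sl2}
For $y\ge1$ we have
\[
\int_{K'}\int_{[N']}|(\mathcal E-\mathcal E_{N'})(na_yk)|^2\,dn\,dk\ll y^{1/8}(1+|\tau|)^A\mathcal S'(F)^2 .
\]
\end{lemma}

\textbf{Proof.} Decompose $F$ under the left action of the torus. By our assumptions only boundedly many characters occur. Each of them is the Weil factor times $\chi|\cdot|^{5/4+i\tau}$, where $\chi$ is a Dirichlet character modulo a fixed power of $2$. We may assume that only one character occurs.

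The Fourier coefficient of $\mathcal E$ at $m\in\Q^\times$ vanishes unless $2^\nu pm\in\Z$. Write $2^\nu pm=nr^2$ with $n$ squarefree. By the classical computation \cite{Sh}, and after twisting $\chi$ by a fixed character modulo $8$ if necessary, this coefficient at $a_yk$ equals
\begin{equation}\label{coeff}
b(m)\frac{L^{(2p)}(3/4+i\tau,\chi\chi_m)}{L^{(2p)}(3/2+2i\tau,\chi^2)}\int_{\R\times\Q_2\times\Q_p}F(w'n(x)a_yk)\bar\psi(mx)\,dx .
\end{equation}
Here $w'$ is the Weyl element. The factor $b(m)$ is a product of uniformly bounded local factors at the primes dividing $r$, so that $b(m)\ll r^\eps$.

We estimate the integral in $L^2(K')$, one place at a time. All three integrals converge absolutely, since the integrand decays like $|x|_v^{-5/4}$. At $\infty$, a change of variables and integration by parts give a factor $O(y^{3/8}(1+|\tau|)^A(1+|m|y)^{-5})$, at the cost of a fixed number of derivatives. At $2$, and at $p$ if $|m|_p\le1$, Minkowski's inequality gives a factor $O(1)$.

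If $|m|_p=p$, we claim that the factor at $p$ is $O(p^{-1/2})$. For $|x|_p>1$, the value $F(w'n(x)k)$ is $F(k)$ times $|x|_p^{-5/4}$ times a function of modulus one which on each annulus is a multiple of a tame character. Only $|x|_p=p$ contributes, and the Gauss sum gives $O(p^{-3/4})$. The integral over $x\in\Z_p$ is the orthogonal projection of $F(w'\,\cdot)$ onto a non-trivial character of $N'(\F_p)$, acting on the left. Since $F(w'\,\cdot)$ is left invariant under the integral torus, $(p-1)/2$ of these projections have the same norm. By Parseval's identity each of them has norm at most $(2/(p-1))^{1/2}\|F\|$. This proves the claim.

We now sum the squares of \eqref{coeff} and suppress the factor $(1+|\tau|)^A\mathcal S'(F)^2$. If $|m|_p\le1$, then $\chi\chi_m$ has conductor $O(|m|)$, and these $m$ contribute $O(1)$ by the convexity bound. For the other $m$ we have $p\nmid nr$ and $\chi_m=\chi_{pn}$. Lemma \ref{quad} gives
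\[
\sum_{|n|r^2\le M}r^\eps|L^{(2p)}(3/4+i\tau,\chi\chi_{pn})|^2\ll(1+|\tau|)^2\big(M+p^{1/3+\eps}M^{1/2+\eps}\big).
\]
Summing dyadically over $M$ with the weight $y^{3/4}p^{-1}(1+My/p)^{-10}$, we obtain
\[
\ll y^{-1/4}+y^{1/4}p^{-1/6+\eps}\min(1,p/y)\ll y^{1/12+\eps}. \qed
\]

\textbf{Proof} of Proposition \ref{degenerate}. We first record two properties of $f$ and $f^*$.

For each $k\in K$, the theta functions $f(\cdot\,k)$ and $f^*(\cdot\,k)$ on the Levi subgroups are spherical at $p$. For $f$ this is clear. The vector $f^*$ is fixed by the stabilizer in $K_p$ of a point of $\mathbb P^2(\F_p)$. The group $P_2(\F_p)$ has two orbits on $\mathbb P^2(\F_p)$, and the stabilizers are conjugate to the Levi subgroup and to $B$. So $f^*(\cdot\,k)$ is fixed by an Iwahori subgroup, and (T4) applies.

Secondly, every $\vartheta\in\boldsymbol\theta_2$ satisfies $\int|\vartheta_{N'}(k)|^2dk\ll\|\vartheta\|^2$, the integral being over the maximal compact subgroup. To see this, use (T1) and integrate over the part $1\le y_2\le2$ of a Siegel set. Hence the $L^2(K)$-Sobolev norms of $(f_t)_N$ and $(f_t^*)_N$ are $O(\mathcal S(f))$.

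Now let $i=1$. The case $i=2$ is the same, with $f$ and $f^*$ exchanged. Consider the two terms of $E(f,t)_{U_2}$ in \eqref{const}. By (T1), the function $(f_t)_N$ transforms under the positive real torus by a character of absolute value
\[
y_2^{1/4}H_1^{1/2}=H_2^{3/8}y_1^{5/8}.
\]
Its right translates by $K$, restricted to the lower right $\SL(2)$, satisfy the assumptions of Lemma \ref{sl2} with $\tau=3t/2$. The non-constant part of the first term therefore has mean square $O(H_2^{3/4}y_1^{1/8}(1+|t|)^A\mathcal S(f)^2)$ over $[N]\times K$.

The second term has absolute value $H_2^{1/2}|f^*|$, and each $f^*(\cdot\,k)$ is a theta function of level $2^\nu$. Its non-constant part decays rapidly in $y_1$, uniformly in $p$, and has mean square $O(H_2y_1^{-1}\mathcal S(f)^2)$. We integrate against $\phi$ by the inequalities of Minkowski and Cauchy--Schwarz. \qed

\section{Proof of Theorems \ref{thm1} and \ref{thm5}}

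\subsection{Truncation}

We prove Proposition \ref{main} by a variant of Arthur's truncation. Recall \eqref{ht}, and define $\hgt_2$ in the same way from $P_2$ and $y_1$. Put
\[
\mathfrak S_i=\{g\in Z(\A)P_i(\Q)\bs G(\A):\ H_i(g)>\hgt_i(g)^3\}.
\]
The canonical filtration of a lattice of rank $3$ has three slopes and two gaps between them \cite{Gr}. The sets $\mathfrak S_1$ and $\mathfrak S_2$ parametrize the lattices for which the first, respectively the second, gap is strictly the larger one, together with the canonical sublattice at that gap. Hence $\mathfrak S_1\sqcup\mathfrak S_2$ injects into $[G]$. Up to a null set, its complement is the compact set of semistable points. There we put $u=\Theta D$, which contributes $O(\|D\|^2)$ to $\|u\|^2$.

We now define and estimate $u$ on $\mathfrak S_1$. The argument for $\mathfrak S_2$ is symmetric. The Fourier expansion along $U_1$ reads
\[
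D(g)=D_{U_1}(g)+D_{\rm gen}(g)+\sum_{\gamma\in B(\Q)\bs P_1(\Q)}C_1(\gamma g),\qquad D_{\rm gen}(g)=\sum_{\gamma\in N'(\Q)\bs\GL_2(\Q)}W_D(\gamma g).
\]
At most one coset $\gamma\in B(\Q)\bs P_1(\Q)$ has $y_2(\gamma g)>1$. We put
\[
u(g)=(\Theta D)(g)-(\Theta_{U_1}D_{U_1})(g)-\sum_{y_2(\gamma g)>1}(\Theta_{U_2}C_1)(\gamma g).
\]
Both subtracted terms have moderate growth, and both integrate to zero over $\mathfrak S_1$ against a cusp form. Indeed, the first term and the set $\mathfrak S_1$ are invariant under $U_1(\A)$. The second integral unfolds to the set $y_1>y_2>1$ in $Z(\A)B(\Q)\bs G(\A)$, and this set and the function $\Theta_{U_2}C_1$ are invariant under $U_2(\A)$.

It remains to bound the four terms in
\begin{equation}\label{four}
u=(\Theta-\Theta_{U_1})D_{U_1}+\Theta D_{\rm gen}+\Theta\sum_{y_2(\gamma g)\le1}C_1(\gamma g)+\sum_{y_2(\gamma g)>1}\big((\Theta-\Theta_{U_2})C_1\big)(\gamma g).
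\end{equation}
A point of $\mathfrak S_1$ has a representative in a Siegel set with $y_1\gg y_2\asymp\hgt_1$. By \eqref{growth} we have on $\mathfrak S_1$
\[
\Theta-\Theta_{U_1}\ll1,\qquad|\Theta|^2\ll(H_1\hgt_1)^{1/2}\le H_1^{2/3}.
\]
The first term in \eqref{four} thus has squared norm $O(\|D\|^2)$. By Rankin--Selberg unfolding and Proposition \ref{generic}, the second term has squared norm
\[
\ll\int_{\substack{Z(\A)N(\A)\bs G(\A)\\ H_1\ge1}}H_1^{2/3}|W_D|^2\,dg\ll\sum_{Y=1,2,4,\dots}Y^{-1/3}\mathcal N_1(D,Y)\ll\mathcal M .
\]

In the third term we bound $|\Theta|^2$ by $(H_1\hgt_1)^{1/2}$, which is invariant under $U_1(\A)$. The functions $C_1(\gamma g)$ involve disjoint sets of characters of $[U_1]$, so they are orthogonal. Unfolding gives the bound
\[
\int_{\substack{Z(\A)B(\Q)\bs G(\A)\\ H_1\ge1,\ y_2\le1}}(H_1\hgt_1)^{1/2}|C_1|^2\,dg .
\]
The function $C_1$ is invariant under $N'(\A)$. On a closed horocycle at height $y_2\le1$, the set where $\hgt_1>V$ has measure $O(1/V)$, so $\hgt_1^{1/2}$ has bounded mean and can be dropped. In the fourth term we have $|\Theta-\Theta_{U_2}|^2\ll H_1^{1/2}y_2^{-1}$ by \eqref{growth}.

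In both terms $y_1\ge1$ and $y_2\ge y_1^{-2}$. By Proposition \ref{degenerate} their squared norms are
\begin{align*}
&\ll\int_1^\infty\int_{y_1^{-2}}^\infty c_1(y_1,y_2)\frac{y_1y_2^{1/2}}{1+y_2}\,\frac{d^\times y_2\,d^\times y_1}{y_1^2y_2^2}\\
&\ll\mathcal M\int_1^\infty\int_{y_1^{-2}}^\infty\frac{y_1^{-1/8}+y_1^{-1}y_2^{1/2}}{1+y_2}\,d^\times y_2\,d^\times y_1\ll\mathcal M .
\end{align*}
This proves Proposition \ref{main}. \qed

\subsection{Applying Bessel's inequality}

From now on we abbreviate $\mathcal L_\pi(s)=L^{(2)}(s,\pi,\sym)$. By \cite[Lemma 4]{BC} this function has poles at most at $0$ and $1$. A pole at $1$ occurs only for symmetric square lifts from $\GL(2)$, see \cite[p.~552]{PPS}. The monodromy operator of such a lift at $p$ has rank $0$ or $2$, while that of $\pi\in\mathcal B(p)$ has rank $1$ by \cite[Section 2]{BC}. So there is no pole at $1$. The function $\mathcal L_\pi$ is a quotient of a Rankin--Selberg and a standard $L$-function, and hence has finite order. The functional equation and the Phragm\'en--Lindel\"of principle give
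\begin{equation}\label{convex}
\mathcal L_\pi(s)\ll\big(p(1+\|\mu_\pi\|)(1+|s|)\big)^{A_1}\qquad(\Re s\ge1/4)
\end{equation}
for an absolute constant $A_1$.

We prove Theorem \ref{thm5}. Suppose first that $\phi$ is smooth and supported in $(t_0-1,t_0+1)$. Let $D_n$ be the wave packet \eqref{D} formed with $f_n^\circ$ and $\phi/\Psi$. Let $u_{n,j}$ be the function that Proposition \ref{main} attaches to $\Theta_jD_n$. By \eqref{period},
\[
\int\phi(t)\mathcal L_\pi(1/2+it)\,dt=\sum_nc_n\sum_j\int_{[G]}(\mathcal X_j\varphi_\pi)\,u_{n,j}.
\]
For fixed $j$ the vectors $\mathcal X_j\varphi_\pi$ are pairwise orthogonal. By \eqref{norm} and the inequalities of Bessel and Minkowski, the left hand side in Theorem \ref{thm5} is
\[
\ll(T+|t_0|)^A\Big(\sum_{n,j}|c_n|\,\|u_{n,j}\|\Big)^2\ll T^Ap^2\int|\phi(t)|^2(1+|t|)^Adt .
\]
A partition of unity extends this to all $\phi\in C_c^\infty(\R)$, after increasing $A$ by $2$. The general case follows by approximation, using \eqref{convex}. \qed

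\subsection{Passing to a single point}

Let $V\in C_c^\infty(1/2,2)$ satisfy $V(1)=1$, and let $\phi(t)=\tilde V(1/2+it)/2\pi$, where $\tilde V$ is the Mellin transform. Then $\int\phi(t)\mathcal L_\pi(1/2+it)\,dt=1$. Theorem \ref{thm5} gives
\begin{equation}\label{mass}
\sum_{\|\mu_\pi\|\le T}\frac1{L(1,\pi,\Ad)}\ll T^Ap^2 .
\end{equation}

Now let $s=1/2+it$ and $X=p^{4A_1}$. Consider the integral of $\mathcal L_\pi(s+z)(X^z-X^{-z})e^{z^2}/z$ over $\Re z=0$. Move it to $\Re z=1/4$, and then move the part containing $X^z$ to $\Re z=-1/4$. By \eqref{convex} we obtain, for $|t|,\|\mu_\pi\|\le T$,
\[
\mathcal L_\pi(s)=\int_\R\mathcal L_\pi(s+iv)\frac{\sin(v\log X)}{\pi v}e^{-v^2}dv+O(T^A).
\]
The square of the kernel has integral $O(T^A\log X)$ against $(1+|t+v|)^A$. The first assertion of Theorem \ref{thm1} follows from Theorem \ref{thm5} and \eqref{mass}. Since $h$ decays rapidly and $L^*(1/2,\pi,\sym)\ll|\mathcal L_\pi(1/2)|$, it implies the upper bound in \eqref{order}. \qed

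\section{Proof of the corollaries}

\subsection{Non-vanishing}

By \cite[Theorem 1]{BC}, $\E\,L^*(1/2,\pi,\sym)$ tends to a positive constant. By Theorem \ref{thm1}, $\E|L^*(1/2,\pi,\sym)|^2\ll\log p$. Corollary \ref{cor2} follows from the Cauchy--Schwarz inequality. \qed

\subsection{Zeros off the critical line}

For the remaining corollaries we need the diagonal term of the Kuznetsov formula. As shown in \cite[Section 7]{BC}, there is an $\eta_0>0$ such that
\begin{equation}\label{kuz}
\E\,\Big|\sum_{m,n\le p^{\eta_0}}a_{m,n}A_\pi(m,n)\Big|^2\ll\sum_{m,n}|a_{m,n}|^2 .
\end{equation}
The $A_\pi(\ell^a,\ell^b)$ are the irreducible characters of $\SU(3)$, evaluated at the Satake parameters. The right hand side of \eqref{kuz} is therefore the mean square in the \emph{random model}, in which the Satake parameters are independent Haar distributed elements of $\SU(3)$.

Let $M_\pi(s)$ be the Dirichlet series $1/\mathcal L_\pi(s)$, truncated at $p^\eta$ for a small $\eta>0$. Up to sign, its coefficient at an odd prime power $\ell^j$ is the character of $\wedge^j{\rm Sym}^2$. For $j=0,1,2$ these representations are irreducible and distinct. Hence by \eqref{kuz}
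\[
\E|M_\pi(1/2+it)|^2\ll\prod_{\ell\le p}\big(1+\ell^{-1}+O(\ell^{-3/2})\big)\ll\log p .
\]
By Theorem \ref{thm1} and the Cauchy--Schwarz inequality, $\E|\mathcal L_\pi M_\pi-1|\ll(1+|t|)^A\log p$ on the critical line. For $\sigma=\Re s\ge3$, the Kim--Sarnak bound gives $\mathcal L_\pi M_\pi-1\ll p^{-\eta(\sigma-2)}$. The three lines theorem for $L^1$-valued functions now yields
\begin{equation}\label{moll}
\E|(\mathcal L_\pi M_\pi)(\sigma+it)-1|\ll(1+|t|)^Ap^{-c(\sigma-1/2)}\log p\qquad(\sigma\ge1/2)
\end{equation}
for some $c>0$.

Put $F=\mathcal L_\pi M_\pi$, $H=2T$ and $\sigma_0=\sigma-1/\log p$. Selberg's lemma \cite[Lemma 14]{Se} states that
\begin{align*}
4H\sum_{\beta+i\gamma}\cos\frac{\pi\gamma}{2H}\,\sinh\frac{\pi(\beta-\sigma_0)}{2H}={}&\int_{-H}^H\cos\frac{\pi t}{2H}\,\log|F(\sigma_0+it)|\,dt\\
&+\int_{\sigma_0}^\infty\sinh\frac{\pi(x-\sigma_0)}{2H}\,\log|F(x+iH)F(x-iH)|\,dx,
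\end{align*}
where the sum runs over the zeros of $F$ with $\beta\ge\sigma_0$ and $|\gamma|\le H$. The left hand side is $\gg N_\pi(\sigma,T)/\log p$. On the right hand side we use $\log|F|\le|F-1|$ and \eqref{moll}. This proves Corollary \ref{cor3}. \qed

\subsection{Zeros on the critical line}

As in Hardy's method, we compare the integral of the $L$-function with the integral of its absolute value.

\begin{lemma}\label{large}
Fix a compact interval $J$ of positive length and $V_0>0$. The set of $\pi$ with $\int_J|\mathcal L_\pi(1/2+it)|\,dt\le V_0$ has mass $o(1)$.
\end{lemma}

\textbf{Proof.} Fix an interval $J'$ whose closure lies in the interior of $J$, and let $0<\delta<1$. For a large constant $\kappa$, the function $s^{-\kappa}\mathcal L_\pi(s)$ is bounded in $\Re s\ge1/2$, so it is the Poisson integral of its boundary values. Split this integral with a smooth cutoff that is supported in $J$ and equal to $1$ near the closure of $J'$. Applying Theorem \ref{thm5} to the outer part, we get
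\begin{equation}\label{poisson}
\int_{J'}|\mathcal L_\pi(1/2+\delta+it)|\,dt\ll\int_J|\mathcal L_\pi(1/2+it)|\,dt+\rho_\pi,\qquad\E\,\rho_\pi^2\ll1,
\end{equation}
uniformly in $\delta$.

Put $\Pi_y(t)=\prod_{2<\ell\le y}L_\ell(1/2+\delta+it,\pi,\sym)^{-1}$. In the random model, $-\log|\Pi_y(t)|$ differs from $\Re\sum_{2<\ell\le y}\lambda_\ell\,\ell^{-1/2-\delta-it}$ by a term of bounded mean square. Here the $\lambda_\ell$ are independent and bounded, $\lambda_\ell$ and $\lambda_\ell^2$ have mean $0$, and $|\lambda_\ell|^2$ has mean $1$. As $y\to\infty$ and $\delta\to0$, the variance of this sum tends to infinity, while its covariance at two fixed distinct points stays bounded. Fix $V,\eps>0$. By the two-dimensional central limit theorem and Chebyshev's inequality, the proportion of $t\in J'$ with $|\Pi_y(t)|<1/V$ tends to $1/2$ in probability. We can therefore fix $\delta$ such that, for all large $y$, this proportion is at most $1/3$ with probability less than $\eps$.

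For fixed $y$ this event is a closed condition on finitely many Satake parameters, which lie in a compact set. By \eqref{kuz} and the Stone--Weierstrass theorem, it has mass $O(\eps)$ for large $p$. Also by \eqref{kuz}, $\E|M_\pi(1/2+\delta+it)-\Pi_y(t)|^2$ is as small as we like, uniformly in $t$, if $y$ and then $p$ are large. Together with \eqref{moll}, this shows that outside a set of mass $O(\eps)$ we have $|\mathcal L_\pi(1/2+\delta+it)|\ge V/4$ on at least a quarter of $J'$. Since $V$ and $\eps$ are arbitrary, the lemma follows from \eqref{poisson}. \qed

\medskip

\textbf{Proof} of Corollary \ref{cor4}. By \eqref{mass} we may restrict to $\|\mu_\pi\|\le T$ for a fixed $T$. Let $\gamma_\pi(t)$ be the product of the local factors of $L(1/2+it,\pi,\sym)$ at $2$ and $\infty$. The functions $1/\gamma_\pi$ lie in a compact family of non-zero entire functions. Hence there are finitely many open subintervals $I'\subseteq I$ such that, for each $\pi$, on one of them $\gamma_\pi\asymp1$ and all derivatives of $\gamma_\pi$ are uniformly bounded. It suffices to consider the $\pi$ belonging to a single $I'$.

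Fix $0\le\phi\in C_c^\infty(I')$ with $\phi=1$ on a compact interval $J$ of positive length, and put
\[
X_\pi=\int\phi(t)\gamma_\pi(t)p^{3it/2}\mathcal L_\pi(1/2+it)\,dt .
\]
The Fourier coefficients of $\phi\gamma_\pi$ on $I'$ decay rapidly, uniformly in $\pi$. Applying Theorem \ref{thm5} to each Fourier mode, we see that $X_\pi$ has bounded mean square over the $\pi$ under consideration.

By the functional equation, $\gamma_\pi(t)p^{3it/2}\mathcal L_\pi(1/2+it)$ is a constant multiple of a real function. If $L(1/2+it,\pi,\sym)$ has no zero in $I'$, then this function does not change sign there, and so $\int_J|\mathcal L_\pi(1/2+it)|\,dt\ll|X_\pi|$. By Lemma \ref{large} and Chebyshev's inequality, the set of such $\pi$ has mass $o(1)+O(V_0^{-2})$ for every $V_0$. \qed

\end{document}
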